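\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=2.2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\X}{\mathcal X}
\newcommand{\II}{\mathrm{II}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

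\begin{document}

\title[Nonlocal kinetic equations with specular reflection]{Nonlocal kinetic equations with specular reflection: \\ optimal regularity and boundary expansions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the equation $\partial_tf+v\cdot\nabla_xf+Lf=F$ in a smooth domain, with specular reflection at the boundary. Here $L$ is an integro-differential operator of order $2s$ in $v$, with bounded jumps and a smooth, possibly non-symmetric, kernel of stable type. We find the optimal regularity of solutions up to the grazing set when $s\ge\frac12$, and for all $s\in(0,1)$ when the boundary is flat.

For symmetric kernels and $s>\frac12$, solutions have H\"older--Zygmund regularity $1+4s$ in $v$ and $\frac{1+4s}{1+2s}$ in $(t,x)$. In general, $1+4s$ is replaced by an explicit function of the argument of the Fourier symbol in the normal direction. When $s=\frac12$ the exponent also depends on the curvature of the boundary, even for symmetric kernels.

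We also identify the first singular term at the grazing set, and we show that it occurs for every operator and every domain under consideration.
\end{abstract}

\maketitle

\section{Introduction and results}

Kinetic equations with nonlocal diffusion in the velocity are the linear models for the Boltzmann equation without angular cutoff. Their interior theory is well developed, and it is the basis of the conditional regularity results for that equation; see \cite{IS1,IS2,IS3}.

Much less is known in domains; see \cite{Ce,De,OS}. Ouyang and Silvestre \cite{OS} proved conditional $L^\infty$ bounds for the Boltzmann equation with the physical boundary conditions, and raised the question of higher regularity up to the boundary. The difficulty lies at the \emph{grazing set}, where the velocity is tangent to the boundary. To our knowledge, the optimal regularity there under specular reflection was unknown even for linear nonlocal equations with constant coefficients.

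\vspace{2mm}

This paper treats the linear problem with specular reflection. We do three things:
\begin{enumerate}
\item[(a)] We prove that bounded weak solutions are classical up to the boundary, and that for symmetric kernels and $s>\frac12$ they have regularity of order $1+4s$.
\item[(b)] We find the exponent that replaces $1+4s$ for non-symmetric kernels, and for curved boundaries when $s=\frac12$.
\item[(c)] We show that these exponents are optimal.
\end{enumerate}

The guiding idea comes from the work of Dipierro, Ros-Oton, Serra and Valdinoci \cite{DRSV} on the elliptic Dirichlet problem. On functions of the normal variable, a stable operator is described by one complex number, the value of its symbol at the normal vector. The boundary behavior is governed by the argument of this number, and so it changes from point to point.

We apply this principle to the normal component of the \emph{velocity}. Non-symmetric operators then appear even if one starts from a symmetric kernel. Indeed, flattening the boundary creates a centrifugal drift in $v$, which has the same order as $L$ when $s=\frac12$.

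\subsection{The setting}

Write $z=(t,x,v)\in\R\times\R^n\times\R^n$. Omitting $(t,x)$ from the notation for $f$, we consider
\begin{equation}\label{L}
Lf(v):=\begin{dcases}
\int_{\R^n}\big(f(v)-f(v+h)\big)K(z,h)\,dh & \text{if } s\in(0,\tfrac12),\\
\mathrm{P.V.}\int_{\R^n}\big(f(v)-f(v+h)\big)K(z,h)\,dh+\mathbf b(z)\cdot\nabla_vf(v) & \text{if } s=\tfrac12,\\
\int_{\R^n}\big(f(v)-f(v+h)+h\cdot\nabla_vf(v)\big)K(z,h)\,dh+\mathbf b(z)\cdot\nabla_vf(v) & \text{if } s\in(\tfrac12,1).
\end{dcases}
\end{equation}
The vector field $\mathbf b$ is smooth, and for some $R_0>0$
\begin{equation}\label{K}
K(z,h)=\frac{k(z,|h|,h/|h|)}{|h|^{n+2s}},\qquad 0\le k\in C^\infty\big(\R^{1+2n}\times[0,\infty)\times S^{n-1}\big),\qquad k(z,r,\cdot)=0\ \text{ for } r\ge R_0.
\end{equation}
We assume that, for all $z$ and all $e\in S^{n-1}$,
\begin{equation}\label{ell}
\int_{S^{n-1}}|e\cdot\omega|^{2s}k(z,0,\omega)\,d\omega>0,\qquad\text{and}\qquad \int_{S^{n-1}}\omega\,k(z,0,\omega)\,d\omega=0\ \text{ if } s=\tfrac12.
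\end{equation}
Freezing $z$ gives a stable operator with kernel $k(z,0,h/|h|)|h|^{-n-2s}$, to which we add the drift $\mathbf b(z)$ only if $s=\frac12$. We denote its Fourier symbol by $\cA(z,\xi)+i\cB(z,\xi)$. The symbol is homogeneous of degree $2s$ in $\xi$. The function $\cA$ is even and positive for $\xi\ne0$, and $\cB$ is odd.

Let $\Omega\subset\R^n$ be a $C^\infty$ domain, $d$ the distance to $\partial\Omega$ and $\nu$ the inward unit normal. Let $\II_x(v,v):=-D^2d(x)v\cdot v$ be the second fundamental form, which is nonnegative if $\Omega$ is convex. We assume throughout that
\begin{equation}\label{geo}
\text{either } s\ge\tfrac12,\quad\text{or } \partial\Omega \text{ is flat in the region under consideration.}
\end{equation}

Given an open set $U\subset\R\times\R^n$, let $D:=\{z:(t,x)\in U,\ x\in\Omega\}$, and define $\overline D$ in the same way with $x\in\overline\Omega$. The problem we study is
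\begin{equation}\label{eq}
\left\{\begin{array}{rcll}
\partial_tf+v\cdot\nabla_xf+Lf&=&F&\text{in } D,\\
f(t,x,v)&=&f\big(t,x,v-2(v\cdot\nu)\nu\big)&\text{for } (t,x)\in U,\ x\in\partial\Omega.
\end{array}\right.
\end{equation}
In analogy with \cite{OS}, a \emph{bounded weak solution} is a function $f\in L^\infty(D)$ which belongs to $L^2_{t,x}H^s_v$ locally in $\overline D$, and such that
\[
\int_Df\,\big(-\partial_t\varphi-v\cdot\nabla_x\varphi+L^*\varphi\big)\,dz=\int_DF\varphi\,dz
\]
for every $\varphi\in C_c^\infty(U\times\R^n)$ satisfying the reflection condition in \eqref{eq}. Here $L^*$ is the adjoint of $L$.

Set $\kappa:=1+2s$. In the scaling of the equation, one derivative in $x$ counts as $\kappa$ derivatives in $v$. Given $\mu>0$, we say that $f\in\cC^\mu$ near a boundary point $z_0$ if, in the intersection of $D$ with a neighborhood of $z_0$, the function $f$ is smooth and
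\begin{equation}\label{Cmu}
\big|D_{t,x}^jD_v^lf\big|\le C_{j,l}\,d(x)^{(\mu-\kappa j-l)/\kappa}\qquad\text{whenever }\ \kappa j+l>\mu.
\end{equation}
This implies that $f$ is $C^\mu$ in $v$ and $C^{\mu/\kappa}$ in $(t,x)$ up to the boundary, where integer exponents are understood in the sense of Zygmund; see Remark \ref{rem-holder}.

\subsection{Symmetric operators}

We begin with the case in which the exponent is constant.

\begin{thm}\label{thm-sym}
Assume \eqref{L}--\eqref{geo}, and suppose that $k(z,0,\cdot)$ is even for every $z$. If $s=\frac12$, suppose in addition that $\mathbf b=0$ and that $\partial\Omega$ is flat. Let $F\in C^\infty(\overline D)$, and let $f$ be any bounded weak solution of \eqref{eq}.

Then, $f\in\cC^{1+4s}$ near every boundary point. In particular, locally up to the boundary,
\[
f\in C^{1+4s}_v\qquad\text{and}\qquad f\in C^{1,\frac{2s}{1+2s}}_{t,x}.
\]
For every such $L$ and $\Omega$, the conclusion fails if $1+4s$ is replaced by a larger number.
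\end{thm}

The closest earlier result concerns second order operators. For these, Ros-Oton and Weidner \cite{RW} proved that solutions with specular reflection are $C^{4,1}$ in the kinetic sense, and that this is optimal. Their exponent $5$ is the value of $1+4s$ at $s=1$. Lower order estimates for that problem had been obtained in \cite{GHJO,DGY,Z} by a mirror extension, which we also use. For second order equations with in-flow or Maxwell conditions we refer to \cite{S,Z} and to the sharp results of Kim and Weidner \cite{KW1,KW2}. The mirror extension alone cannot give Theorem \ref{thm-sym}, because in general it makes both the coefficients and the right hand side discontinuous.

\subsection{Non-symmetric operators and curvature}

Let $z=(t,x,v)$ be a grazing point, that is, $x\in\partial\Omega$ and $v\cdot\nu(x)=0$. Set
\[
\cB_\Omega(z):=\begin{cases}\cB(z,\nu)&\text{if } s\ne\frac12,\\ \cB(z,\nu)-\II_x(v,v)&\text{if } s=\frac12,\end{cases}
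\]
and
\begin{equation}\label{beta}
\gamma^*(z):=s-\frac1\pi\arctan\left(\frac{\cB_\Omega(z)}{\cA(z,\nu)}\right),\qquad\qquad \beta(z):=\frac{1+2s+2\gamma^*(z)}{1+2s-2\gamma^*(z)}.
\end{equation}
Apart from the curvature term, $\gamma^*$ is the Dirichlet exponent of the adjoint operator found in \cite{DRSV}. We always have $2s<\beta<\infty$, and $\beta=1+4s$ exactly when $\cB_\Omega=0$. As the equation couples different velocities, we also need
\[
\beta_*(t,x):=\inf\big\{\beta(t,x,v)\,:\,v\cdot\nu(x)=0\big\}.
\]

\begin{thm}\label{thm-main}
Assume \eqref{L}--\eqref{geo}. Let $F\in C^\infty(\overline D)$, and let $f$ be any bounded weak solution of \eqref{eq}. Let $z_0=(t_0,x_0,v_0)\in\overline D$ with $x_0\in\partial\Omega$, and let $\mu>0$ satisfy
\begin{equation}\label{mu}
\mu\le\beta\ \text{ at all grazing points near } z_0,\qquad\text{and}\qquad \mu<\beta_*(t_0,x_0)+1+2s.
\end{equation}

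Then, $f\in\cC^\mu$ near $z_0$.

Moreover, $f$, $Lf$ and $\partial_tf+v\cdot\nabla_xf$ are continuous up to the boundary, and the reflection condition holds pointwise.
\end{thm}

The second condition in \eqref{mu} is automatic if $\mu<1+4s$ or if $\mu\le\beta_*$. The dependence of the constants in \eqref{Cmu} on $f$ and $F$ is only through $\|f\|_{L^\infty}$ and finitely many derivatives of $F$ on a compact set.

For the truncated half-Laplacian, the regularity is decided by the geometry.

\begin{cor}\label{cor-half}
Let $s=\frac12$ and $\mathbf b=0$, and suppose that $K$ agrees with the kernel of $\sqrt{-\Delta_v}$ for small $|h|$. Then,
\[
\beta(t,x,v)=\frac{3\pi+2\arctan\II_x(v,v)}{\pi-2\arctan\II_x(v,v)}.
\]
If $\Omega$ is convex, the solutions in Theorem \ref{thm-main} are $\cC^3$ near every boundary point. Near a grazing point $z_0$ with $\II_{x_0}(v_0,v_0)<0$ they are $\cC^\mu$ for all $\mu<\beta(z_0)$, and $\beta(z_0)\in(1,3)$. Neither $3$ nor $\beta(z_0)$ can be replaced by a larger number.
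\end{cor}

\subsection{Boundary expansions and optimality}

The optimality statements above come from the next result. Let $\phi_\beta(w):=|w|^\beta$ if $\beta$ is not an even integer, and $\phi_\beta(w):=w^\beta\log|w|$ otherwise.

\begin{thm}\label{thm-opt}
Assume \eqref{L}--\eqref{geo}. Let $z_0$ be a grazing point such that $\beta:=\beta(z_0)<\beta_*(t_0,x_0)+1+2s$.
\begin{itemize}
\item[(a)] There is $\eps_\circ>0$ such that every $f$ as in Theorem \ref{thm-main} satisfies
\[
f(t_0,x_0,v_0+w\nu)=p(w)+c_f\,\phi_\beta(w)+O\big(|w|^{\beta+\eps_\circ}\big)\qquad\text{as } w\to0,
\]
for some polynomial $p$ and some $c_f\in\R$.
\item[(b)] There are a neighborhood $U$ of $(t_0,x_0)$, a function $F\in C^\infty(\overline D)$, and a bounded weak solution $f$ of \eqref{eq} with $c_f\neq0$.
\end{itemize}
\end{thm}

The exponent is consistent with a formula of Profeta and Simon \cite{PS} for integrated stable processes. They computed the moments of small order $\beta$ of the velocity at the first return to zero, which equal $\sin(\pi g(\beta+1))/\sin(\pi(1-g)(\beta+1))$, with $g=\gamma^*/\kappa$ in our notation. At the value \eqref{beta} the two sines agree. We do not use this fact.

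Since $\beta>2s$, the singular profile grows too fast for a direct use of the blow-up argument of \cite{DRSV}. We show instead that solutions can be differentiated indefinitely along certain vector fields tangent to the grazing set. This reduces the problem to one space dimension, with a stable operator that depends on the grazing point. A double Mellin transform turns the reduced problem into a first order recurrence, which we solve explicitly. Reading exponents from the poles of a Mellin transform goes back to Kondrat'ev \cite{Ko}; see \cite{DRVW} for a recent use in a nonlocal elliptic problem.

\begin{rem}
Our results are linear, and we make no claim about the Boltzmann equation itself. Jumps longer than $R_0$ are allowed only as part of the smooth right hand side $F$. The case $s<\frac12$ with a curved boundary, in which the centrifugal drift has higher order than $L$, remains open.
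\end{rem}

\subsection{Organization of the paper}

Section \ref{sec2} contains the flattening of the boundary and the energy estimate. In Section \ref{sec3} we prove tangential regularity and a first estimate in the normal variables. Section \ref{sec4} solves the one-dimensional problem. We prove Theorem \ref{thm-main} in Section \ref{sec5}, and the remaining results in Section \ref{sec6}. Two constructions needed there are given in Appendices \ref{secA} and \ref{secB}.

\section{Basic properties}\label{sec2}

We write $\jb\xi:=(1+|\xi|^2)^{1/2}$. Let $m_0:=0$, $\frac12$ or $1$ according to whether $s<\frac12$, $s=\frac12$ or $s>\frac12$, and set
\[
\delta:=\frac{2s-m_0}{\kappa}\in\Big(0,\frac1\kappa\Big).
\]
We denote by $\Psi^m$ the class of properly supported pseudodifferential operators in $v$, with symbols locally in $S^m_{1,0}$, that depend smoothly on $(t,x)$. We use their standard calculus, including parametrices and G\aa rding's inequality; see \cite[Section 18.1]{H}.

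All our estimates involve finitely many seminorms of the data, and the neighborhoods that we choose do not depend on the solution. In particular, every statement below is uniform for bounded families of data.

\begin{lem}\label{lem-symbol}
We have $L\in\Psi^{2s}$. For $|\xi|\ge1$, the symbol of $L$ differs from $\cA+i\cB$ by a symbol of order $m_0$.
\end{lem}

\begin{proof}
The symbol is smooth in $\xi$, and $L$ is properly supported, because $K$ has bounded support in $h$. Let $K_0$ be the frozen stable kernel, and let $\chi$ be a radial cutoff equal to $1$ near $0$. Write $K=K_0+(\chi-1)K_0+K_1$.

The second term contributes a constant, a function that decays rapidly with all its derivatives for $|\xi|\geq1$, and, if $s>\frac12$, a linear function of $\xi$. The kernel $K_1$ has bounded support, and $|D_z^jD_h^lK_1|\le C|h|^{1-n-2s-l}$. By a dyadic decomposition in $h$, it contributes a symbol of order $0$ if $s<\frac12$, and of any positive order if $s=\frac12$. If $s>\frac12$, it contributes a symbol of order $2s-1$ plus a linear function.
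\end{proof}

\subsection{Flattening the boundary}

Fix $(t_0,x_0)\in U$ with $x_0\in\partial\Omega$. Let $\Phi_0(x')$ parametrize $\partial\Omega$ near $x_0$, with $\Phi_0$ affine in the flat case, and set $\Phi(x',y):=\Phi_0(x')+y\,\nu(\Phi_0(x'))$. We use the coordinates
\[
x=\Phi(x',y),\qquad v=D\Phi(x',y)(v',w).
\]
Then $y=d(x)$ and $w=v\cdot\nabla d(x)$, and the reflection at $y=0$ is $w\mapsto-w$. We collect the tangential variables in $z':=(t,x',v')$, so that the grazing points are those of the form $(z',y,w)=(z',0,0)$.

In these coordinates the equation reads
\begin{equation}\label{P}
Pf:=Yf+Tf=F\quad\text{in }\{y>0\},\qquad\qquad Y:=\partial_t+v'\cdot\nabla_{x'}+w\,\partial_y .
\end{equation}
Here $(t,x',y)$ lies in a small cylinder $V\subset\{|y|<1\}$, symmetric in $y$, and $(v',w)\in\R^n$. The Jacobian does not depend on the velocity. Hence the weak formulation becomes $\int fP^*\varphi=\int F\varphi$, for all test functions that are even in $w$ on $\{y=0\}$.

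The operator $T$ is the sum of the transformed $L$ and a smooth drift in $(v',w)$. This drift vanishes in the flat case, and its $w$ component is $v\cdot\nabla_xw=D^2d\,v\cdot v$. By \eqref{geo} and Lemma \ref{lem-symbol}, $T\in\Psi^{2s}$, and the real part of its symbol is at least $c|\xi|^{2s}$ for large frequencies, locally uniformly. Its kernel is supported at bounded distance from the diagonal, and $Tg\ge0$ wherever $g$ attains a global maximum in the velocity.

From now on $\xi\in\R$ is the variable dual to $w$, and $\xi'$ is dual to $v'$. At $y=w=0$ and $\xi'=0$, the symbol of $T$ equals
\[
\psi_{z'}(\xi):=\big(\cA+i\cB_\Omega\sign\xi\big)|\xi|^{2s}
\]
up to order $m_0$, where $\cA=\cA(z,\nu)$ and $\cB_\Omega=\cB_\Omega(z)$ are evaluated at the corresponding grazing point. We define
\begin{equation}\label{P0}
P_0:=w\,\partial_y+\psi_{z'}(D_w),\qquad \theta(z'):=\frac\pi2+\arctan\frac{\cB_\Omega}{\cA}\in(0,\pi),\qquad \lambda(z'):=\frac{\pi}{\theta(z')}>1.
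\end{equation}
Since $2\theta/\pi=1+2s-2\gamma^*$, formula \eqref{beta} says that
\begin{equation}\label{betalambda}
\beta=\kappa\lambda-1.
\end{equation}

\subsection{The mirror extension}

Let $\mathcal R(z',y,w):=(z',-y,-w)$. We extend $f$ and $F$ to $\mathcal R$-invariant functions $\tilde f$ and $\tilde F$. Let $\tilde T$ be $T$ for $y>0$, and its conjugate by $\mathcal R$ for $y<0$. The field $Y$ commutes with $\mathcal R$, and $\varphi+\varphi\circ\mathcal R$ is admissible for every test function $\varphi$. Therefore,
\[
\tilde P\tilde f:=(Y+\tilde T)\tilde f=\tilde F\qquad\text{in the sense of distributions in } V\times\R^n.
\]
Conversely, a bounded $\mathcal R$-invariant solution of this equation satisfies the weak formulation of \eqref{P}. Indeed, the invariant extension of an admissible test function is Lipschitz in $y$ and smooth in the other variables, so it can be used after mollifying in $y$.

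Let $\cH^{\pm s}$ be the space of $L^2$ functions of $(t,x',y)$ with values in $H^{\pm s}(\R^n)$, and set $\|g\|_\cE:=\|g\|_{\cH^s}+\|Yg\|_{\cH^{-s}}$. The first inequality below is a weak form of the hypoelliptic estimates in \cite{B}.

\begin{lem}\label{lem-energy}
There is $\sigma_\circ>0$ with the following property. For every cutoff $\zeta$ there is a cutoff $\zeta'$ such that, for all $g\in\cE_\loc$,
\[
\|\zeta g\|_{H^{\sigma_\circ}(\R^{1+2n})}\le C\|\zeta g\|_\cE\le C'\big(\|\zeta\tilde Pg\|_{\cH^{-s}}+\|\zeta'g\|_{L^2}\big).
\]
\end{lem}

\begin{proof}
Let $u:=\zeta g$. Mollification in $(t,x',y)$ commutes with $Y$, so $\langle Yu,u\rangle=0$. G\aa rding's inequality then gives $\|u\|_{\cH^s}\le C(\|\tilde Pu\|_{\cH^{-s}}+\|u\|_{L^2})$, and the same bound follows for $Yu=\tilde Pu-\tilde Tu$ in $\cH^{-s}$. Now $\tilde Pu=\zeta\tilde Pg+(Y\zeta)g+[\tilde T,\zeta]g$, and the commutator has order $2s-1<s$. This proves the second inequality.

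For the first one, let $u_k$ be the Fourier transform of $u$ in $(t,x',y)$ at a frequency $k$ with $|k|\geq1$. Then $(Yu)_k=i|k|\,\ell\,u_k$, where $\ell$ is an affine function of the velocity whose coefficients form a unit vector. For $r\in(0,1]$, the set $\{|\ell|\le2r\}$ meets the support of $u_k$ in measure at most $Cr$. By the H\"older and Sobolev inequalities, the integral of $|u_k|^2$ over this set is at most $Cr^a\|u_k\|_{H^s}^2$, for some $a>0$.

Next we test the identity for $(Yu)_k$ with $\overline{u_k}\,\chi(\ell/r)/\ell$, where $\chi\geq0$ is smooth, vanishes on $[-1,1]$, and equals $1$ outside $[-2,2]$. The factor $\chi(\ell/r)/\ell$ has $C^1$ norm at most $Cr^{-2}$. Adding the two contributions,
\[
\|u_k\|_{L^2}^2\le C\big(r^a+|k|^{-1}r^{-2}\big)\big(\|u_k\|_{H^s}^2+\|(Yu)_k\|_{H^{-s}}^2\big).
\]
We choose $r=|k|^{-1/4}$ and integrate in $k$.
\end{proof}

\section{Tangential regularity}\label{sec3}

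This section leads to Proposition \ref{prop-start}, which is the starting point of the iteration in Section \ref{sec5}.

\subsection{Differentiating the equation}

Consider the commuting vector fields
\[
\partial_t,\ \ \partial_{x_i'}\quad(\text{of weight } 1),\qquad\qquad \partial_{v_i'},\ \ y\partial_y,\ \ w\partial_w\quad(\text{of weight } 2).
\]
They commute with $\mathcal R$, and their flows preserve $\{y>0\}$ and $\{y<0\}$. The letter $Z$ denotes a product of these fields, and its weight is the sum of the weights of the factors.

\begin{prop}\label{prop-tang}
Let $f$ be a bounded weak solution of \eqref{P}, and assume that $ZF$ is locally bounded up to $\{y=0\}$ for every $Z$. Then, for every $Z$ and $\eps>0$, we have $Z\tilde f\in\cE_\loc$ and, locally,
\begin{equation}\label{Zf}
|Zf|\le C\,(y|w|)^{-\eps}.
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1.} Let $X$ be one of the fields, and let $g\in\cE_\loc$ satisfy $X\tilde Pg\in\cH^{-s}_\loc$. If $X$ has weight $2$, suppose also that $\partial_tg,\nabla_{x'}g\in L^2_\loc$, so that $w\partial_yg\in\cH^{-s}_\loc$. We claim that $Xg\in\cE_\loc$.

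We use the familiar iteration on incremental quotients; compare \cite{IS3}. Let $\Theta_\tau$ be the flow of $X$, and $\Delta_\tau g:=g\circ\Theta_\tau-g$. Conjugation by $\Theta_\tau$ changes $\tilde T$ by an operator of size $O(\tau)$ from $\cH^s_\loc$ to $\cH^{-s}_\loc$. It leaves $Y$ unchanged if $X$ has weight $1$, and otherwise it changes $Y$ by $\pm\tau\partial_{x_i'}$ or by $(e^{\pm\tau}-1)w\partial_y$. Thus $\tilde P\Delta_\tau g=O(\tau)$ in $\cH^{-s}_\loc$, and Lemma \ref{lem-energy} gives
\begin{equation}\label{dq}
\|\zeta\Delta_\tau g\|_{H^{\sigma_\circ}}\le C\|\zeta\Delta_\tau g\|_\cE\le C|\tau|+C\|\zeta'\Delta_\tau g\|_{L^2}.
\end{equation}
We may take $\sigma_\circ\in(0,1)$ irrational. Suppose that $\Delta_\tau g=O(|\tau|^a)$ in $L^2_\loc$, where $a<1$ is an integer multiple of $\sigma_\circ$. By \eqref{dq}, $\Delta_\tau^2g=O(|\tau|^{a+\sigma_\circ})$ in $L^2_\loc$. Iterating the identity $2\Delta_\tau=\Delta_{2\tau}-\Delta_\tau^2$, we get $\Delta_\tau g=O(|\tau|^{\min\{1,a+\sigma_\circ\}})$. Starting from $a=0$, we reach the exponent $1$ in finitely many steps, and then \eqref{dq} proves the claim.

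\vspace{2mm}

\noindent\emph{Step 2.} We show that $Z\tilde f\in\cE_\loc$ by induction on the weight. For weight $0$ this follows from the equation. Suppose that it holds for all weights less than $m$, and let $XZ$ have weight $m$.

The fields of weight $1$ commute with $Y$. The commutator of $Y$ with a field of weight $2$ is $-\partial_{x_i'}$ or $\pm w\partial_y$. The commutator of $w\partial_y$ with any of the fields is a multiple of $w\partial_y$. Hence $X\tilde PZ\tilde f-XZ\tilde F$ is a linear combination of terms of two kinds:
\begin{itemize}
\item $T'Z'\tilde f$, where $T'$ is in $\Psi^{2s}$ on each side of $\{y=0\}$ and $Z'$ has weight at most $m-1$;
\item $\partial_{x_i'}Z'\tilde f$ and $w\partial_yZ'\tilde f$, where $Z'$ has weight at most $m-2$.
\end{itemize}
Since $w\partial_y=Y-\partial_t-v'\cdot\nabla_{x'}$, all these terms are in $\cH^{-s}_\loc$ by the inductive hypothesis. If $X$ has weight $2$, then $\partial_tZ$ and $\partial_{x_i'}Z$ have weight $m-1$. So Step 1 applies to $g=Z\tilde f$.

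\vspace{2mm}

\noindent\emph{Step 3.} In the variables $(z',\log y,\log|w|)$, the operators $Z$ are the usual partial derivatives. On a box of unit size in these variables, Step 2 bounds every Sobolev norm of $f$ by $C(y|w|)^{-1/2}$. Interpolating between $L^\infty$ and a Sobolev norm of high order, we obtain \eqref{Zf}.
\end{proof}

\subsection{A scale of spaces}

Let $\hat g:=\int e^{-iw\xi}g\,dw$ be the Fourier transform in $w$. For $m\in\R$, let $I^m$ be the space of distributions $g(z',w)$, compactly supported in $z'$, such that $\hat g$ is a function, smooth for $\xi\ne0$, and all the seminorms
\[
|g|_{m,j}:=\max_{|a|+l\le j}\ \sup_{z',\,\xi\ne0}\ \jb\xi^m\big|\partial_{z'}^a(\xi\partial_\xi)^l\hat g\big|
\]
are finite. These are conormal distributions, as in \cite[Section 18.2]{H}. The seminorms are log-convex in $m$. By interpolation on unit boxes in $(z',\log|\xi|)$, they also satisfy
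\begin{equation}\label{interp}
|g|_{m,j}\le C|g|_{m,0}^{1-j/J}|g|_{m,J}^{j/J},\qquad j\le J.
\end{equation}

\begin{lem}\label{lem-I}
Let $\chi\in C_c^\infty(\R)$ be equal to $1$ near $0$. Then, multiplication by $1-\chi(w)$ is continuous from $I^m$ to $I^{m'}$, for all $m$ and $m'$.

On distributions supported in a fixed compact set, multiplication by $w$ is continuous from $I^m$ to $I^{m+1}$, and operators in $\Psi^k$ are continuous from $I^m$ to $I^{m-k}$.
\end{lem}

\begin{proof}
Split $\hat g=H_0+H_1$ smoothly, with $H_0$ supported in $\{|\xi|\le2\}$ and $H_1$ in $\{|\xi|\ge1\}$. Then $\hat\chi*H_0$ is a Schwartz function, and $H_1$ is a standard symbol of order $-m$. The function $\hat\chi/2\pi$ has integral one and its higher moments vanish. By Taylor's formula, $\hat\chi*H_1/2\pi-H_1$ is a Schwartz function. This proves the first assertion.

It also shows that $|\partial_{z'}^a\partial_\xi^l\hat g|\le C\jb\xi^{-m-l}$ when $g$ has compact support, which gives the assertion on $wg$. Finally, the symbol of an operator in $\Psi^k$ may be cut off in the velocity, and then written as $\int e^{i(v',w)\cdot\omega}p_\omega(\xi',\xi)\,d\omega$, where the seminorms of $p_\omega$ decay rapidly in $\omega$. The multiplier $p_\omega$ acts as claimed, because $|\partial_\xi^lp_\omega|\le C\jb{\xi'}^{|k|+l}\jb\xi^{k-l}$ and the Fourier transform of $g$ in $(v',w)$ decays rapidly in $\xi'$. The exponential factor costs only a power of $\jb\omega$.
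\end{proof}

For $\varrho\in\R$, we say that $g(z',y,w)$ belongs to $\X^\varrho$ if it is a smooth function of $y\in(0,1]$ with values in every $I^m$, and
\begin{equation}\label{X}
|\partial_y^Ng(\cdot,y,\cdot)|_{m,j}\le C\,y^{-(N+m/\kappa-\varrho)_+-\eps}\qquad\text{for all } N,j\in\mathbb N_0,\ \ m\ge0,\ \ \eps>0.
\end{equation}
By integration from $y=1$, it is enough to check \eqref{X} for large $N$. We write $\X_c^\varrho$ for the functions in $\X^\varrho$ with compact support in $\{0\le y<1\}$. Compactly supported functions that are smooth up to $\{y=0\}$ lie in every $\X^\varrho$.

\begin{lem}\label{lem-X}
The spaces $\X^\varrho$ have the following properties.
\begin{itemize}
\item[(a)] The operators $Z$ preserve $\X^\varrho$, and multiplication by $y$ maps it to $\X^{\varrho+1}$. The operators $\jb{D_w}$ and $\psi_{z'}(D_w)$ map it to $\X^{\varrho-1/\kappa}$ and $\X^{\varrho-2s/\kappa}$, respectively.
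\item[(b)] For $k\ge0$, operators in $\Psi^k$ map $\X_c^\varrho$ to $\X_c^{\varrho-k/\kappa}$. If $Q\in\Psi^{-\infty}$, then $\jb{D_w}Q$ maps $\X_c^\varrho$ to $\X^\varrho$.
\item[(c)] If $g$ vanishes near $y=1$ and $\partial_yg\in\X^{\varrho-1}$, then $g\in\X^\varrho$.
\item[(d)] If $g\in\X^\varrho$, then $|\partial_{z'}^a\partial_y^N\partial_w^lg|\le Cy^{-(N+(l+1)/\kappa-\varrho)_+-\eps}$. In particular, $g$ is continuous up to $\{y=0\}$ if $\varrho>1/\kappa$.
\item[(e)] Let $g\in\X_c^{1/\kappa}$, and suppose that for all large $N$ and all $r>0$
\begin{equation}\label{sharp}
|\partial_y^N\hat g|\le Cy^{\varrho-N}\big(y|\xi|^\kappa\big)^{-r}.
\end{equation}
Then $g\in\X_c^\varrho$, and $|\partial_y^N\partial_w^lg|\le Cy^{\varrho-N-(l+1)/\kappa}$ whenever this exponent is negative.
\end{itemize}
\end{lem}

\begin{proof}
Parts (a)--(c) follow from the definition, the Leibniz rule and Lemma \ref{lem-I}. Part (d) follows by Fourier inversion, taking $m$ slightly larger than $l+1$.

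For (e), write $\hat g=\hat\chi*\hat g/2\pi$, with $\chi(w)=1$ on the support of $g$. Then \eqref{sharp} with small $r$ gives $\sup|\partial_y^N\hat g|\le Cy^{\varrho-N-r}$. Using \eqref{sharp} with $r=m/\kappa$ on $\{|\xi|\geq1\}$, we obtain \eqref{X} for $j=0$ and large $N$. For other $j$ we use \eqref{interp} with $J$ large, and the fact that $g\in\X^{1/\kappa}$.

For the last bound and large $N$, we integrate $|\xi|^l|\partial_y^N\hat g|$ in $\xi$, using \eqref{sharp} with small $r$ where $y|\xi|^\kappa\le1$ and with large $r$ elsewhere. Smaller values of $N$ follow by integration from $y=1$.
\end{proof}

\subsection{A first estimate in the normal variables}

\begin{prop}\label{prop-start}
Let $f$ be a bounded weak solution of \eqref{P}, with $F$ locally in $\X^\varrho$ for some $\varrho>1/\kappa$. Then, $f$ is locally in $\X^{1/\kappa}$, and its trace on $\{y=0\}$ is even in $w$.
\end{prop}

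\begin{proof}
\emph{Step 1.} Let us write $g\in B(m,a)$ if, for every cutoff $\zeta$,
\[
(y\partial_y)^N(\zeta g)=O(y^{-a-\eps})\quad\text{in } I^{m'},\qquad\text{for all } N,\ \ \eps>0,\ \ m'<m.
\]
Proposition \ref{prop-tang} applies by Lemma \ref{lem-X}(a),(d). Decompose $Z(\zeta f)$ dyadically in $w$. By \eqref{Zf}, the piece supported where $|w|\sim r$ has Fourier transform at most $C_Jy^{-\eps}r^{1-\eps}(1+r|\xi|)^{-J}$. Summing over $r$, we find that $f\in B(1,0)$.

Let $Q\in\Psi^{-2s}$ be a parametrix of $T$, so that $Q_\infty:=\mathrm{Id}-QT\in\Psi^{-\infty}$. The equation gives
\begin{equation}\label{param}
f=QF-Q\big(y^{-1}w\,(y\partial_yf)\big)+\big(Q_\infty-Q(\partial_t+v'\cdot\nabla_{x'})\big)f.
\end{equation}
Suppose that $f\in B(1+j\kappa,j)$. By Lemma \ref{lem-I} and the hypothesis on $F$, the first two terms on the right of \eqref{param} are in $B(1+(j+1)\kappa,j+1)$. The operator in the last term maps $B(m,j+1)$ to $B(m+2s,j+1)$ for every $m$. Using \eqref{param} finitely many times, we get $f\in B(1+(j+1)\kappa,j+1)$. By induction and log-convexity in $m$,
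\begin{equation}\label{first}
(y\partial_y)^N(\zeta f)=O\big(y^{-(m-1)_+/\kappa-\eps}\big)\quad\text{in } I^m,\qquad\text{for all } m\geq0.
\end{equation}

\vspace{2mm}

\noindent\emph{Step 2.} Let $g:=\zeta f$. Estimate \eqref{first} gives \eqref{X} with $\varrho=1/\kappa$ if $m\ge1$ or $N=0$. Let now $N\ge1$. We have
\[
w\,\partial_y^Ng=\partial_y^{N-1}\big(\zeta F+(Y\zeta)f+[T,\zeta]f-\partial_tg-v'\cdot\nabla_{x'}g-Tg\big).
\]
By \eqref{first}, this is $O(y^{-(N-1)-2s/\kappa-2\eps})=O(y^{-N+1/\kappa-2\eps})$ in $I^{1+\eps}$. Its Fourier transform is $i\partial_\xi\partial_y^N\hat g$. Integrating from $\xi=\pm\infty$ we obtain \eqref{X} for $m=0$, and the range $0<m<1$ follows by log-convexity.

\vspace{2mm}

\noindent\emph{Step 3.} For $m<1$, the bound for $\partial_yg$ in $I^m$ is integrable in $y$. Hence $f$ has a trace on $\{y=0\}$, attained in $L^2_\loc$. Integrating by parts in $\{y>\eps\}$ and letting $\eps\to0$, we see that the weak formulation is equivalent to $\int_{\{y=0\}}wf\varphi=0$ for all $\varphi$ that are even in $w$. This means that the trace is even.
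\end{proof}

\section{The one-dimensional problem}\label{sec4}

Here we fix $z'$ and drop it from the notation. Recall the definitions of $P_0$, $\theta$ and $\lambda$ in \eqref{P0}.

\begin{prop}\label{prop-1D}
Let $g\in\X_c^{1/\kappa}$ have an even trace, and assume that $\jb{D_w}P_0g\in\X^{\varrho-1}$ for some $\varrho>1/\kappa$.
\begin{itemize}
\item[(a)] If $0<\varrho_1<\varrho$ and $\varrho_1\le\lambda$, then for all $N>\varrho$ and $r>0$
\[
|\partial_y^N\hat g(y,\xi)|\le Cy^{\varrho_1-N}\big(y|\xi|^\kappa\big)^{-r}.
\]
\item[(b)] If $\lambda<\varrho_1<\min\{\varrho,2\lambda\}$, then there is a constant $q$ such that
\[
\big|\hat g(0,\xi)-q|\xi|^{-\kappa\lambda}\big|\le C|\xi|^{-\kappa\varrho_1}.
\]
\end{itemize}
The constants are uniform when $(\cA,\cB_\Omega)$ ranges over a compact subset of $(0,\infty)\times\R$.
\end{prop}

\begin{proof}
Let $G:=P_0g$, so that $i\partial_\xi\partial_y\hat g+\psi\hat g=\hat G$. For $\xi>0$, set
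\[
\eta:=\xi^\kappa/\kappa,\qquad H_\pm(y,\eta):=\hat g(y,\pm\xi),\qquad c_\pm:=\pm i\psi(\pm1)=|\psi(1)|\,e^{\pm i\theta}.
\]
Powers of $c_\pm$ are defined with the arguments $\pm\theta$. The equation becomes
\begin{equation}\label{KG}
\partial_\eta\partial_yH_\pm=c_\pm H_\pm\mp i\xi^{-2s}\hat G(y,\pm\xi),\qquad y,\eta>0.
\end{equation}
The functions $H_+$ and $H_-$ agree at $y=0$, because the trace is even. They also agree at $\eta=0$, because $\hat g$ is continuous in $\xi$.

\vspace{2mm}

\noindent\emph{Step 1. The recurrence.} For $0<\Re\sigma<1/\kappa$ and $\Re b>0$, put $a:=b-\sigma$ and
\[
M_\pm(\sigma,b):=-\frac{c_\pm^b}{\Gamma(a+1)\Gamma(b)}\int_0^\infty\!\!\int_0^\infty y^a\eta^{b-1}\partial_yH_\pm\,dy\,d\eta.
\]
The integral converges absolutely by \eqref{X}, with $m$ slightly larger than $\kappa\Re b$. In the same way, \eqref{X} justifies the integrations by parts below. Integrating by parts in $\eta$ in $M_\pm(\sigma,b)$, and in $y$ in $M_\pm(\sigma,b+1)$, we get
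\[
M_\pm(\sigma,b)-M_\pm(\sigma,b+1)=\frac{c_\pm^b}{\Gamma(a+1)\Gamma(b+1)}\iint y^a\eta^b\big(\partial_\eta\partial_yH_\pm-c_\pm H_\pm\big)\,dy\,d\eta.
\]
We use \eqref{KG} and $d\eta=\xi^{2s}d\xi$, and we integrate by parts $N>\varrho$ times in $y$. This gives
\begin{equation}\label{rec}
M_\pm(\sigma,b)-M_\pm(\sigma,b+1)=R_\pm(\sigma,b),
\end{equation}
where
\[
R_\pm(\sigma,b):=\frac{\mp i(-1)^Nc_\pm^b}{\Gamma(a+N+1)\Gamma(b+1)}\iint y^{a+N}\eta^b\,\partial_y^N\hat G(y,\pm\xi)\,dy\,d\xi.
\]

By hypothesis, $|\partial_y^N\hat G|\le C\jb\xi^{-1-m}y^{\varrho-1-N-m/\kappa-\eps}$ for all $m\ge0$, and the same holds after applying powers of $y\partial_y$ and $\xi\partial_\xi$. Taking $m$ slightly larger than $\kappa(\Re b)_+$, we see that $R_\pm$ is holomorphic in a neighborhood of the larger region
\begin{equation}\label{region}
0<\Re\sigma<\varrho,\qquad \Re b\ge0,
\end{equation}
and that the integral defining it decays rapidly in $\tau:=\Im\sigma$ and $p:=\Im b$. In what follows, the real parts of $\sigma$ and $b$ stay in compact subsets of the ranges \eqref{region}, and $J$ is arbitrary. By Stirling's formula,
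\begin{equation}\label{Rbound}
|R_\pm(\sigma,b)|\le C_J\jb\tau^{-J}\jb p^{-J}e^{E_\pm(p)},\qquad\qquad E_\pm(p):=\frac\pi2\big(|p|+|p-\tau|\big)\mp\theta p.
\end{equation}

The two matching conditions now read
\begin{equation}\label{match}
e^{-i\theta\sigma}M_+(\sigma,\sigma)=e^{i\theta\sigma}M_-(\sigma,\sigma),\qquad\qquad M_+(\sigma,0)=M_-(\sigma,0),
\end{equation}
where $M_\pm$ is extended to $\Re b=0$ by \eqref{rec}. Indeed, for $b=\sigma$ we have
\begin{equation}\label{traceM}
\Gamma(\sigma)c_\pm^{-\sigma}M_\pm(\sigma,\sigma)=\int_0^\infty\eta^{\sigma-1}H_\pm(0,\eta)\,d\eta,
\end{equation}
and letting $b\downarrow0$ we find $M_\pm(\sigma,0)=-\Gamma(1-\sigma)^{-1}\int_0^\infty y^{-\sigma}\partial_y\hat g(y,0)\,dy$.

\vspace{2mm}

\noindent\emph{Step 2. Solving the recurrence.} We drop the sign $\pm$ in this step, and we use the classical method of integrating against a periodic kernel. Let $b$ and $b_0$ have nonnegative real parts, and imaginary parts $p$ and $p_0$. Choose $r_0\in[1,2]$ so that $\Re b$ and $\Re b_0$ are at distance at least $\frac14$ from $r_0+\mathbb Z$, and let
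\[
W(u):=\pi\cot\pi(u-b)-\pi\cot\pi(u-b_0).
\]
This function has period one. If $I$ is the interval with endpoints $p$ and $p_0$, then
\[
|W(r_0+ip')|\le Ce^{-2\pi\dist(p',I)}.
\]
For fixed $\sigma$ with $0<\Re\sigma<1/\kappa$, the function $M(\sigma,u)$ is bounded in the strip $r_0\le\Re u\le r_0+1$ by a power of $|u|$ times $e^{(\pi+\theta)|\Im u|}$. Since $\theta<\pi$, we may apply the residue theorem to $MW$ in this strip. By \eqref{rec},
\[
M(\sigma,b')-M(\sigma,b_0')=-\frac1{2\pi i}\int_{\Re u=r_0}R(\sigma,u)W(u)\,du,
\]
where $b'$ and $b_0'$ are the integer translates of $b$ and $b_0$ in the strip. Using \eqref{rec} again, we see that
\[
\Delta(\sigma;b,b_0):=M(\sigma,b)-M(\sigma,b_0)
\]
equals this integral plus a bounded number of terms $\pm R(\sigma,b+j)$ and $\pm R(\sigma,b_0+j)$, with arguments in \eqref{region}. This expression involves only $R$. Hence it continues $\Delta$ holomorphically to $0<\Re\sigma<\varrho$. The identity $\Delta(\sigma;b,b_1)=\Delta(\sigma;b,b_0)+\Delta(\sigma;b_0,b_1)$ persists by analytic continuation.

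Let us estimate $\Delta$. The function $E$ is convex and $2\pi$-Lipschitz. Therefore, if $E(p_0)\le E(p)$,
\[
E(p')-2\pi\dist(p',I)\le\min\{E(p'),E(p)\}\qquad\text{for all } p'\in\R.
\]
We also have $E(p)\ge(\pi-\theta)|p|-\frac\pi2|\tau|$ and $E(p')\le2\pi(|p'|+|\tau|)$. Thus either $|p|\le C(|p'|+|\tau|)$, or $E(p')\le E(p)-\frac12(\pi-\theta)|p|$. In both cases,
\begin{equation}\label{minE}
e^{\min\{E(p'),E(p)\}}\le C_J\jb{p'}^J\jb\tau^J\jb p^{-J}e^{E(p)}.
\end{equation}
Combining these inequalities with \eqref{Rbound}, we conclude that
\begin{equation}\label{Dbound}
|\Delta(\sigma;b,b_0)|\le C_J\jb\tau^{-J}\jb p^{-J}e^{E(p)}\qquad\text{whenever }\ E(p_0)\le E(p).
\end{equation}

\vspace{2mm}

\noindent\emph{Step 3. The poles.} Let $d_\pm(\sigma):=\Delta_\pm(\sigma;\sigma,0)$. Solving the linear system \eqref{match}, we obtain
\begin{equation}\label{solve}
M_\pm(\sigma,0)=\frac{e^{-i\theta\sigma}d_+-e^{i\theta\sigma}d_-}{2i\sin(\theta\sigma)},\qquad\qquad M_\pm(\sigma,\sigma)=e^{\pm i\theta\sigma}\,\frac{d_+-d_-}{2i\sin(\theta\sigma)}.
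\end{equation}
Hence $M_\pm(\sigma,b)=M_\pm(\sigma,0)+\Delta_\pm(\sigma;b,0)$ extends meromorphically to \eqref{region}. Its only possible poles are simple ones at $\sigma=\lambda,2\lambda,\dots$, and the residues are bounded and independent of $b$.

Note that $E_\pm(0)=\frac\pi2|\tau|$ and $E_\pm(\tau)=\frac\pi2|\tau|\mp\theta\tau$. By \eqref{Dbound} and the antisymmetry of $\Delta_\pm$,
\[
|d_\pm|\le C_J\jb\tau^{-J}e^{\pi|\tau|/2}\max\{1,e^{\mp\theta\tau}\}.
\]
At a fixed positive distance from $\lambda\mathbb Z$ we have $|\sin(\theta\sigma)|\ge ce^{\theta|\tau|}$. Since $|e^{\pm i\theta\sigma}|=e^{\mp\theta\tau}$, formula \eqref{solve} yields
\begin{equation}\label{ends}
|M_\pm(\sigma,0)|\le C_J\jb\tau^{-J}e^{E_\pm(0)},\qquad\qquad |M_\pm(\sigma,\sigma)|\le C_J\jb\tau^{-J}e^{E_\pm(\tau)}.
\end{equation}
The function $E_\pm$ is piecewise linear, with corners at $0$ and $\tau$, and it tends to $+\infty$ at both ends. So we can choose $b_0\in\{0,\sigma\}$ such that $p_0=\Im b_0$ minimizes $E_\pm$. We write $M_\pm(\sigma,b)=M_\pm(\sigma,b_0)+\Delta_\pm(\sigma;b,b_0)$, and we use \eqref{Dbound}, \eqref{ends}, and \eqref{minE} with $p'=p_0$. The result is that, away from the poles,
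\begin{equation}\label{Mbound}
|M_\pm(\sigma,b)|\le C_J\jb\tau^{-J}\jb p^{-J}e^{E_\pm(p)}.
\end{equation}

\vspace{2mm}

\noindent\emph{Step 4. Inversion.} Let $N>\varrho$. We integrate by parts in $y$ in the definition of $M_\pm$ and invert the Mellin transform in both variables. For $r>0$ and $0<\varrho_0<\min\{\varrho_1,1/\kappa\}$, this gives
\[
\partial_y^NH_\pm=\frac{(-1)^N}{(2\pi i)^2}\int_{\Re\sigma=\varrho_0}\int_{\Re b=r}\Gamma(b-\sigma+N)\Gamma(b)\,c_\pm^{-b}M_\pm(\sigma,b)\,y^{\sigma-N}(y\eta)^{-b}\,db\,d\sigma.
\]
The factor $\Gamma(b-\sigma+N)\Gamma(b)c_\pm^{-b}$ is holomorphic for $\Re\sigma<\varrho$, and it is bounded by $C\jb\tau^C\jb p^Ce^{-E_\pm(p)}$. By \eqref{Mbound} the integrand decays rapidly, so we may move the line of integration in $\sigma$.

For (a), we move it to $\Re\sigma=\varrho_2\in(\varrho_1,\varrho)$. Since the poles are more than one unit apart, we can choose $\varrho_2$ among two fixed numbers so that its distance to $\lambda\mathbb Z$ is bounded below. The new integral is at most $Cy^{\varrho_2-N}(y\eta)^{-r}$. A pole at $j\lambda$ contributes at most $Cy^{j\lambda-N}(y\eta)^{-r}$. As $y\le1$ and $\lambda\ge\varrho_1$, part (a) follows.

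For (b), the left hand side of \eqref{traceM} decays rapidly in $\tau$, by \eqref{ends} and Stirling's formula. We invert \eqref{traceM} and move the line to $\Re\sigma=\varrho_1$. The only pole crossed is $\sigma=\lambda$.
\end{proof}

\section{Boundary regularity}\label{sec5}

We now combine Propositions \ref{prop-start} and \ref{prop-1D} to obtain Theorem \ref{thm-main}.

\subsection{Reduction to one dimension}

\begin{lem}\label{lem-freeze}
Let $g\in\X_c^\varrho$, and suppose that $wg\in\X^{\varrho'}$ for some $\varrho'\le\varrho+\delta$. Then, $(P-P_0)g\in\X^{\varrho'-2s/\kappa}$.
\end{lem}

\begin{proof}
Note that $\X^{\varrho-m_0/\kappa}\subset\X^{\varrho'-2s/\kappa}$. Let $T'$ be the operator obtained by evaluating the symbol of $T$ at $y=w=0$. By Taylor's formula, $T=T'+yT_1+wT_2$ with $T_1,T_2\in\Psi^{2s}$. Thus
\[
(P-P_0)g=(\partial_t+v'\cdot\nabla_{x'})g+yT_1g+[w,T_2]g+T_2(wg)+\big(T'-\psi_{z'}(D_w)\big)g.
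\]
Since $[w,T_2]\in\Psi^{2s-1}\subset\Psi^{m_0}$, the first four terms lie in $\X^{\varrho'-2s/\kappa}$ by Lemma \ref{lem-X}.

By Lemma \ref{lem-symbol} and the mean value theorem in $\xi'$, the symbol of the last operator is bounded by $C\jb{\xi'}^C\jb\xi^{m_0}$, and so are its derivatives with respect to $\partial_{z'}$ and $\xi\partial_\xi$. The powers of $\jb{\xi'}$ are absorbed by derivatives of $g$ in $v'$. Hence the last term is in $\X^{\varrho-m_0/\kappa}$.
\end{proof}

\subsection{The iteration}

Let $\Sigma:=\{(t_0,x_0)\}\times\R^n$, and let $\lambda_*\ge1$ be the infimum of $\lambda$ over the grazing points of $\Sigma$. For $z\in\Sigma$, we write $f\in\X^\varrho(z)$ if $\zeta f\in\X^\varrho$ for some cutoff $\zeta$ equal to $1$ near $z$. At grazing points we always use cutoffs of the form
\begin{equation}\label{cutoff}
\zeta=\zeta_1(z')\zeta_2(y)\zeta_3(w),
\end{equation}
where $\zeta_3$ is even and each factor equals $1$ near the point. Such cutoffs preserve the evenness of the trace. For later use, we allow right hand sides of finite regularity.

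\begin{prop}\label{prop-iter}
Let $f$ be a bounded weak solution of \eqref{P}, with $F$ locally in $\X^{\bar\varrho-2s/\kappa}$ for some $\bar\varrho>1$. Let $z_0\in\Sigma$.
\begin{itemize}
\item[(a)] If $z_0$ is not grazing, then $f\in\X^\varrho(z_0)$ for all $\varrho<\min\{\lambda_*+1,\bar\varrho\}$.
\item[(b)] If $z_0$ is grazing and $\varrho<\min\{\lambda(z_0)+\delta,\lambda_*+1,\bar\varrho\}$, then $\jb{D_w}P_0(\zeta f)\in\X^{\varrho-1}$ for every $\zeta$ as in \eqref{cutoff} supported close enough to $z_0$.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Step 1.} Suppose that $f\in\X^{\varrho_*}(\tilde z)$ for all $\tilde z\in\Sigma$, and that $f\in\X^\varrho(z)$ for one point $z\in\Sigma$, where $\varrho,\varrho_*\ge1/\kappa$. Set
\[
\varrho':=\min\{\varrho+\delta,\ \varrho_*+1,\ \bar\varrho\}.
\]
We claim that, if $\zeta$ is supported close enough to $z$, then $g:=\zeta f$ satisfies
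\begin{equation}\label{gain}
wg\in\X^{\varrho'}\qquad\text{and}\qquad\jb{D_w}P_0g\in\X^{\varrho'-1}.
\end{equation}

Fix a cutoff $\zeta'$, equal to $1$ near $z$, with $\zeta'f\in\X^\varrho$. Take $\zeta$ supported in the interior of $\{\zeta'=1\}$. Then $Pg=G_1+G_2$, where
\[
G_1:=\zeta F+(Y\zeta)f+[T,\zeta](\zeta'f),\qquad\qquad G_2:=-\zeta\,T\big((1-\zeta')f\big).
\]
By Lemma \ref{lem-X}, $G_1\in\X^{\varrho'-2s/\kappa}$. The term $G_2$ involves only a compact set of velocities. By a partition of unity, $f$ is of class $\X^{\varrho_*}$ for those velocities and for $(t,x)$ in a neighborhood of $(t_0,x_0)$, and we take $\zeta$ supported over that neighborhood. Since $\zeta T(1-\zeta')\in\Psi^{-\infty}$, both $G_2$ and $\jb{D_w}G_2$ belong to $\X^{\varrho_*}\subset\X^{\varrho'-1}$.

Next, $Tg\in\X^{\varrho+1/\kappa-1}\subset\X^{\varrho'-1}$, and therefore
\[
\partial_y(wg)=G_1+G_2-\partial_tg-v'\cdot\nabla_{x'}g-Tg\in\X^{\varrho'-1}.
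\]
By Lemma \ref{lem-X}(c), $wg\in\X^{\varrho'}$. Lemma \ref{lem-freeze} now shows that $P_0g-G_2\in\X^{\varrho'-2s/\kappa}$, a space that $\jb{D_w}$ maps to $\X^{\varrho'-1}$. This proves \eqref{gain}.

\vspace{2mm}

\noindent\emph{Step 2.} If $z$ is not grazing, we divide by $w$ in \eqref{gain} and get $f\in\X^{\varrho'}(z)$. If $z$ is grazing, let $0<\varrho_1<\min\{\varrho',\lambda(z)\}$, and shrink $\zeta$ so that $\lambda>\varrho_1$ on $\supp\zeta_1$. We apply Proposition \ref{prop-1D}(a) for each $z'$, and then Lemma \ref{lem-X}(e). This gives $f\in\X^{\varrho_1}(z)$.

By Proposition \ref{prop-start}, we can start with $\varrho=\varrho_*=1/\kappa$. We first apply the improvement at all points of $\Sigma$, keeping $\varrho=\varrho_*$. In finitely many steps we reach any given $\varrho_*<\min\{\lambda_*,\bar\varrho\}$. We then fix $\varrho_*$ and iterate at $z_0$ alone. This proves (a). If $z_0$ is grazing, it gives $f\in\X^\varrho(z_0)$ for all $\varrho<\min\{\lambda(z_0),\lambda_*+1,\bar\varrho\}$, and one more use of \eqref{gain} proves (b).
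\end{proof}

The regularity theorem now follows.

\begin{proof}[Proof of Theorem \ref{thm-main}]
Since $F$ is smooth, $\bar\varrho$ is as large as we wish. Let $\varrho_1:=(\mu+1)/\kappa$. By \eqref{betalambda}, condition \eqref{mu} says that $\varrho_1\le\lambda$ at the grazing points near $z_0$, and that $\varrho_1<\lambda_*+1$.

If $z_0$ is grazing, Proposition \ref{prop-iter}(b) holds for some $\varrho>\varrho_1$. Proposition \ref{prop-1D}(a) then gives \eqref{sharp} for $\zeta f$, with exponent $\varrho_1$. If $z_0$ is not grazing, then $f\in\X^\varrho(z_0)$ for some $\varrho>\varrho_1$. In both cases, Lemma \ref{lem-X}(d),(e) shows that $f\in\X^{\varrho_1}(z_0)$ and that, near $z_0$,
\begin{align}
|\partial_{z'}^a\partial_y^N\partial_w^kf|&\le Cy^{-(\kappa N+k-\mu)_+/\kappa-\eps},\label{fin1}\\
|\partial_y^N\partial_w^kf|&\le Cy^{(\mu-\kappa N-k)/\kappa}\qquad\text{if }\ \kappa N+k>\mu.\label{fin2}
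\end{align}

We return to the original variables. Let $\kappa j+l>\mu$. By the chain rule, $D_{t,x}^jD_v^lf$ is a combination, with smooth coefficients, of derivatives $\partial_{z'}^a\partial_y^N\partial_w^kf$ with $N\le j$ and $|a|+N+k\le j+l$. Hence $\kappa N+k\le\kappa j+l$, and equality forces $a=0$. We use \eqref{fin2} for the terms with equality, and \eqref{fin1} with small $\eps$ for the others. This proves \eqref{Cmu}.

Finally, since $\beta>2s$, at each point of $\Sigma$ we can take $\mu>2s$, that is, $\varrho_1>1$. By compactness, near any compact part of $\Sigma$ the function $f$ is of class $\X^\varrho$ for some $\varrho>1$. Then $Lf$ is locally in $\X^{\varrho-2s/\kappa}$, and $\varrho-2s/\kappa>1/\kappa$. By Lemma \ref{lem-X}(d), $f$ and $Lf$ are continuous up to the boundary. The remaining assertions follow from the equation and Proposition \ref{prop-start}.
\end{proof}

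\begin{rem}\label{rem-holder}
We recall why \eqref{Cmu} implies H\"older--Zygmund regularity. Let $e:=\nu(x_0)$, fix an integer $N>\mu$, and for small $r>0$ set
\[
f_r(t,x,v):=\sum_{j<N}\frac{(-r)^j}{j!}(e\cdot\nabla_x)^jf(t,x+re,v).
\]
Near $x_0$ we have $d(x+re)\ge cr$. By \eqref{Cmu} and Taylor's formula with integral remainder,
\[
|f-f_r|\le Cr^{\mu/\kappa},\qquad |D^N_{t,x}f_r|\le Cr^{\mu/\kappa-N},\qquad |D_v^Nf_r|\le Cr^{(\mu-N)/\kappa}.
\]
Choosing $r=|h|$, we see that the $N$-th differences of $f$ in $(t,x)$ with step $h$ are $O(|h|^{\mu/\kappa})$. Choosing $r=|h|^\kappa$, we see that those in $v$ are $O(|h|^\mu)$.
\end{rem}

\section{Boundary expansions and optimality}\label{sec6}

The proof of Theorem \ref{thm-opt} uses two more results, which are established in the appendices. The first one provides a singular approximate solution.

\begin{prop}\label{prop-profile}
Let $z_0=(z_0',0,0)$ be a grazing point, let $\zeta$ be as in \eqref{cutoff}, and let $\lambda_1$ be the minimum of $\lambda$ on $\supp\zeta_1$. Then, there is a real function $f_1\in\X_c^{\lambda_1}$, supported in $\supp\zeta$ and with an even trace, such that $P_0f_1\in\X^{\lambda_1}$ and
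\[
\hat f_1(z_0',0,\xi)=q_1|\xi|^{-\kappa\lambda(z_0)}+O(|\xi|^{-J})\qquad\text{as }|\xi|\to\infty,
\]
for some $q_1\ne0$ and all $J$.
\end{prop}

The second one allows us to correct the error.

\begin{lem}\label{lem-exist}
For every bounded $G$ there is a bounded weak solution of $Pg=G$ in $(V\cap\{y>0\})\times\R^n$, with specular reflection, such that $\|g\|_{L^\infty}\le C\|G\|_{L^\infty}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm-opt}]
Let $\lambda_0:=\lambda(z_0)$. By hypothesis, $\lambda_0<\lambda_*+1$.

\vspace{2mm}

\noindent\emph{Step 1.} Let $f$ be as in Proposition \ref{prop-iter}, with $\bar\varrho>\lambda_0$. By Propositions \ref{prop-iter}(b) and \ref{prop-1D}(b), there are $\eps_1>0$, a cutoff $\zeta$ and a number $q(f)$ such that
\begin{equation}\label{q}
\big|\widehat{\zeta f}(z_0',0,\xi)-q(f)|\xi|^{-\beta-1}\big|\le C|\xi|^{-\beta-1-\eps_1}\qquad\text{for }|\xi|\ge1.
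\end{equation}
The number $q(f)$ is linear in $f$, and by Lemma \ref{lem-I} it does not depend on $\zeta$.

Up to a rapidly decaying term, the Fourier transform of $\zeta_3(w)|w|^\beta$ is $-2\Gamma(\beta+1)\sin(\pi\beta/2)|\xi|^{-\beta-1}$. When $\beta$ is an even integer we differentiate this formula in $\beta$. In all cases, the Fourier transform of $\zeta_3\phi_\beta$ is a nonzero multiple of $|\xi|^{-\beta-1}$, up to a rapidly decaying term. Subtracting a suitable multiple of $\zeta_3\phi_\beta$ from the trace of $\zeta f$, we are left with a function whose Fourier transform is $O(\jb\xi^{-\beta-1-\eps_1})$. Such a function is $C^{\beta+\eps_\circ}$ for small $\eps_\circ>0$. This proves (a), with $c_f$ equal to a fixed nonzero multiple of $q(f)$.

\vspace{2mm}

\noindent\emph{Step 2.} Let $f_1$ be given by Proposition \ref{prop-profile}, with a cutoff so small that $\bar\varrho:=\lambda_1+\delta>\lambda_0$. We have $\partial_y(wf_1)=P_0f_1-\psi_{z'}(D_w)f_1\in\X^{\lambda_1-2s/\kappa}$, and so $wf_1\in\X^{\lambda_1+1/\kappa}$. By Lemma \ref{lem-freeze},
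\[
F_1:=Pf_1\in\X_c^{\bar\varrho-2s/\kappa}.
\]
Since $\lambda_1>1$, the function $f_1$ is continuous up to the boundary and belongs to $\cH^s$. As its trace is even, it is a bounded weak solution of $Pf_1=F_1$. Moreover, $q(f_1)=q_1\ne0$.

For small $r>0$, let $F^r(z',y,w):=F_1(z',y+r,w)$. This function is smooth up to $\{y=0\}$. The differences $F_1-F^r$ are bounded in $\X_c^{\bar\varrho-2s/\kappa}$, because the right hand side of \eqref{X} decreases in $y$. By Lemma \ref{lem-X}(d), they tend to zero uniformly as $r\to0$.

Let $g_r$ be the solution of $Pg_r=F_1-F^r$ given by Lemma \ref{lem-exist}. Then $\|g_r\|_{L^\infty}\to0$, and \eqref{q} holds for $g_r$ with $\zeta$, $\eps_1$ and $C$ independent of $r$. Consequently,
\[
|q(g_r)|\le C|\xi|^{\beta+1}\|g_r\|_{L^\infty}+C|\xi|^{-\eps_1}\qquad\text{for all }|\xi|\ge1.
\]
Letting first $r\to0$ and then $|\xi|\to\infty$, we find that $q(g_r)\to0$. For small $r$, the function $f:=f_1-g_r$ is a bounded weak solution with smooth right hand side $F^r$, and $q(f)\ne0$. This proves (b).
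\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sym} and Corollary \ref{cor-half}]
A solution with $c_f\ne0$ is not $C^\mu$ in $v$ for any $\mu>\beta(z_0)$. Under the hypotheses of Theorem \ref{thm-sym} we have $\cB_\Omega=0$, and so $\beta\equiv\beta_*\equiv1+4s$. The result follows from Theorems \ref{thm-main} and \ref{thm-opt}.

In Corollary \ref{cor-half} we have $\cA=1$ and $\cB_\Omega=-\II_x(v,v)$, which gives the formula for $\beta$. If $\Omega$ is convex then $\beta\ge3$, with equality at $v=0$. So Theorem \ref{thm-main} applies with $\mu=3$, and Theorem \ref{thm-opt} applies at $v_0=0$. If $\II_{x_0}(v_0,v_0)<0$, then $\beta(z_0)<3\le\beta_*+2$, and both theorems apply at $z_0$.
\end{proof}

\appendix

\section{The singular profile}\label{secA}

\begin{proof}[Proof of Proposition \ref{prop-profile}]
We keep the notation $c_\pm$ and $\eta=|\xi|^\kappa/\kappa$ of Section \ref{sec4}, and we take $z'$ near $\supp\zeta_1$. Let $\omega_\pm:=c_\pm^{1/2}$, which has positive real part. For $\pm\xi>0$, define
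\[
S(z',y,\xi):=\omega_\pm^{-\lambda}\int_0^\infty e^{-\omega_\pm(py+\eta/p)}\,p^{-\lambda-1}\,dp.
\]
Then $\partial_\eta\partial_yS=c_\pm S$, that is,
\begin{equation}\label{Seq}
i\partial_\xi\partial_yS+\psi_{z'}S=0\qquad\text{for }\xi\ne0.
\end{equation}
Since $\theta\lambda=\pi$, the boundary value
\begin{equation}\label{Strace}
S(z',0,\xi)=\Gamma(\lambda)c_\pm^{-\lambda}\eta^{-\lambda}=-\Gamma(\lambda)\big(|c_+|\eta\big)^{-\lambda}
\end{equation}
is even in $\xi$. For $N>\lambda$, a change of variables gives
\[
\partial_y^NS=(-1)^N\omega_\pm^{N-\lambda}\,y^{\lambda-N}\int_0^\infty e^{-\omega_\pm(p+y\eta/p)}\,p^{N-\lambda-1}\,dp.
\]
This function is continuous across $\xi=0$, where both limits equal $(-1)^N\Gamma(N-\lambda)y^{\lambda-N}$. Moreover, for all $J$,
\begin{equation}\label{Sbound}
\big|\partial_{z'}^a(\xi\partial_\xi)^l\partial_y^NS\big|\le Cy^{\lambda-N}(1+|\log y|)^{|a|}(1+y\eta)^{-J}.
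\end{equation}

The function $S$ itself is too singular at $\xi=0$. To correct this, fix an integer $N_0$ larger than the maximum of $\lambda+1$ on $\supp\zeta_1$, and define $u$ by
\[
\hat u:=\zeta_1\bigg(S-\sum_{j<N_0}\frac{(y-1)^j}{j!}\,\partial_y^jS\big|_{y=1}\bigg)=\zeta_1\int_1^y\frac{(y-y')^{N_0-1}}{(N_0-1)!}\,\partial_y^{N_0}S(z',y',\xi)\,dy'.
\]
The function $u$ is real, because $\omega_-=\overline{\omega_+}$. By \eqref{Sbound} and the second formula, $u\in\X^{\lambda_1}$, and $\partial_y\hat u$ is continuous across $\xi=0$. Also, $\partial_\xi\partial_y^{N_0}S=i\psi_{z'}\partial_y^{N_0-1}S$ by \eqref{Seq}. Hence, for each $y>0$, the Fourier transform of $P_0u$ is a bounded and rapidly decaying function, and so are its derivatives in $z'$. By \eqref{Seq} and the first formula, it is a polynomial in $y$. Therefore $P_0u$ is smooth up to $\{y=0\}$.

Now we cut off. We have
\[
P_0(\zeta_2\zeta_3u)=\zeta_2\zeta_3P_0u+(\partial_y\zeta_2)\zeta_3\,wu+\zeta_2\Big[(1-\zeta_3)\psi_{z'}(D_w)u-\psi_{z'}(D_w)\big((1-\zeta_3)u\big)\Big].
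\]
The first two terms are smooth up to $\{y=0\}$ and compactly supported. The last one is in $\X^{\lambda_1}$, by Lemma \ref{lem-I}.

Finally, $\hat u(z',0,\xi)$ is bounded, and for $|\xi|\ge1$ it differs from $\zeta_1$ times \eqref{Strace} by a rapidly decaying function. The same holds for its derivatives in $z'$. Thus the odd part $u_o(z',w)$ of the trace of $u$ is smooth, and $f_1:=\zeta_2\zeta_3(u-u_o)$ has all the required properties.
\end{proof}

\section{Existence of bounded solutions}\label{secB}

\begin{proof}[Proof of Lemma \ref{lem-exist}]
We use vanishing viscosity for the mirror extension. Write $V=(t_1,t_2)\times B$. We may assume that the coefficients are defined on a slightly larger cylinder. Let $\chi_j\in C_c^\infty(B\times\R^n)$ take values in $[0,1]$, and be equal to $1$ on any given compact set for large $j$. Let $T_j$ be obtained by mollifying the coefficients of $\tilde T$ in $y$ at scale $1/j$. Let $G_j$ be smooth and compactly supported, with $|G_j|\le\|G\|_{L^\infty}$ and $G_j\to\tilde G$ almost everywhere. Consider the problem
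\[
\partial_tg_j+\chi_j\big(v'\cdot\nabla_{x'}+w\partial_y+T_j\big)g_j-\tfrac1j\Delta g_j=G_j\quad\text{in }(t_1,t_2)\times\R^{2n},\qquad g_j|_{t=t_1}=0,
\]
where $\Delta$ is the Laplacian in $\R^{2n}$. This is a perturbation of the heat equation by an operator of order less than $2$ with smooth coefficients. Hence it has a solution that lies in every Sobolev space in the $2n$ variables.

Each $T_j$ is an average of operators that satisfy the maximum principle and, locally uniformly, G\aa rding's inequality. The maximum principle gives $|g_j|\le(t_2-t_1)\|G\|_{L^\infty}$. Testing the equation with $\zeta^2g_j$, as in Lemma \ref{lem-energy}, shows that $g_j$ is bounded in $\cH^s_\loc$.

For every test function $\varphi$ we have $T_j^*\varphi\to\tilde T^*\varphi$ in $L^1$. Thus a weak-$*$ limit $g$ of a subsequence belongs to $L^\infty\cap\cH^s_\loc$ and solves $\tilde Pg=\tilde G$. Since $\tilde P$ commutes with $\mathcal R$, the restriction of $\frac12(g+g\circ\mathcal R)$ to $\{y>0\}$ is the desired solution.
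\end{proof}

\end{document}
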